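\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fA}{\mathfrak A}
\newcommand{\tB}{\widetilde B}
\newcommand{\tT}{\widetilde T}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\re}{Re}

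\begin{document}

\title[Derived equivalences between quadratic unipotent blocks]
{Derived equivalences between quadratic unipotent blocks of general linear, unitary and symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Srinivasan matched quadratic unipotent $\ell$-blocks of $GL(n,q)$ and $U(n,q)$ with those of $Sp(2m,q)$, and found perfect isometries between them when $\ell>\max(n,m)$ and $q>2m$. We prove that matched blocks are derived equivalent whenever their defect groups are abelian. This follows from a Mackey formula for Lusztig induction from $d$-split Levi subgroups, which we prove in the integral derived category of an arbitrary finite reductive group. We also obtain Brou\'e's abelian defect group conjecture for all blocks of $U(n,q)$ and $Sp(2m,q)$ at all odd primes not dividing $q$.
\end{abstract}

\maketitle

\section{Introduction}

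Let $G$ be a connected reductive group defined over $\mathbb F_q$, with Frobenius map $F$, and let $\ell$ be a prime not dividing $q$. An irreducible character of $G^F$ is quadratic unipotent if its Lusztig series is labelled by an element $s$ with $s^2=1$. An $\ell$-block is quadratic unipotent if it contains such a character. For odd $q$ and $\ell$, and under a condition on the order of $q$ modulo $\ell$, Srinivasan \cite{Sr} matched these blocks of the groups $GL(n,q)$ or $U(n,q)$ with those of the groups $Sp(2m,q)$. She proved that matched blocks are perfectly isometric if $q>2m$ and $\ell$ divides the order of neither Weyl group.

A perfect isometry is expected to come from a derived equivalence. Here this would follow from the abelian defect group conjecture of Brou\'e \cite{Br}. The conjecture was proved for $GL(n,q)$ by Chuang and Rouquier \cite{CR}. At linear primes it was proved for unipotent blocks of unitary and symplectic groups by Dudas, Varagnolo and Vasserot \cite{DVV1,DVV2}, using work of Livesey \cite{Li}, and for $SO(2m+1,q)$ by Li, Liu and Zhang \cite{LLZ}. However, in three of the four cases of \cite{Sr} the prime $\ell$ is not linear for the symplectic group.

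The geometric form of the conjecture (\cite{BMM,BM,DM}; see the survey \cite{Ro}) asks that the cohomology of a Deligne--Lusztig variety attached to a $d$-split Levi subgroup $L$ be a tilting complex. For Coxeter tori in good characteristic this is a theorem of Dudas and Rouquier \cite{DR}. Very recently Eteve \cite{E2} showed that the Ext-algebras of the complexes attached to suitable roots of the full twist are concentrated in degree $0$. This is the case where $L$ is a maximal torus, and it is the closest earlier work. The Levi subgroups attached to the blocks of \cite{Sr} are in general not tori.

In this paper we prove that the Mackey formula holds, as a direct sum decomposition of complexes of bimodules over $\ell$-adic integers, for any two $d$-split Levi subgroups of $G$ and suitable parabolic subgroups (Theorem \ref{mackey}). There is no condition on $G$, $q$, $d$ or $\ell$. From this we derive our main theorem, Theorem \ref{main}: \emph{blocks which correspond under Srinivasan's map are derived equivalent as soon as their defect groups are abelian}. Thus perfect isometries are replaced by derived equivalences, and $\ell$ and $q$ need no longer be large compared with $n$ and $m$. We also obtain Brou\'e's conjecture for all blocks of $U(n,q)$ and $Sp(2m,q)$ when $\ell$ is odd (Corollary \ref{broue}), and derived equivalences for unipotent blocks of groups of every type (Corollary \ref{unip}). We do not obtain equivalences for non-abelian defect groups.

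Our method is to write the left side of the Mackey formula as a trace of Frobenius on the Hecke category, twisted by braids. This point of view on Deligne--Lusztig theory is developed in \cite{E1,GRV}; we prove what we need of it. The braids do not preserve the Bruhat decomposition of the Hecke category. We therefore let that decomposition mutate with a pair of complex cocharacters, as exceptional collections do in Picard--Lefschetz theory \cite{Se,SS}. The main point is that this process has no monodromy. At a pair of eigenvectors of Frobenius it gives an invariant decomposition, whose traces are the terms of the Mackey formula.

Section 2 recalls the blocks in question. Sections 3 and 4 set up kernels and their traces. In Section 5 we construct the mutated decompositions, and in Section 6 we prove the Mackey formula. Section 7 produces tilting complexes, and in Section 8 we return to the classical groups.

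\medskip\noindent Notation: $\cO$ is the ring of integers in a sufficiently large finite extension of $\mathbb Q_\ell$, and $k$ is its residue field. The unipotent radical of $P$ is $U_P$, and ${}^xL=xLx^{-1}$. The cyclic group of order $r$ is $\mathbf Z_r$. All functors are derived, and Tate twists are ignored. In a semiorthogonal decomposition $\langle\cA_1,\dots,\cA_r\rangle$ we have $\Hom(\cA_j,\cA_i)=0$ for $j>i$. We write $\cA^\perp$ for the category of objects receiving no nonzero map from $\cA$, and ${}^\perp\cA$ for the dual notion. A subcategory is admissible if its inclusion has both adjoints.

\section{Quadratic unipotent blocks}

In this section $q$ and $\ell$ are odd. Let $e$ and $f$ be the orders of $q$ and $q^2$ modulo $\ell$, and let $\ell^a$ be the $\ell$-part of $q^{2f}-1$. As in \cite{Sr}, $G^F$ is one of
\begin{equation}\label{groups}
GL(n,q)\ \ (e\text{ even}),\qquad U(n,q)\ \ (e\not\equiv2\bmod4),\qquad Sp(2m,q).
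\end{equation}
The following is part of the classification of blocks in \cite{FS1,FS2,CE2,KM}; see also \cite[\S5]{FLZ} and \cite[\S3]{Sr}. It needs no lower bound on $q$.

\begin{theorem}\label{class}
Let $b$ be a quadratic unipotent block of $G^F$. There is an $e$-split Levi subgroup $L$ with $L^F=T_1\times T_2\times G'$, and a character $\lambda=1\times\mathcal E\times\chi$ of $L^F$, with the following properties.

(i) $T_i$ is a product of $w_i$ cyclic tori. They have order $q^{2f}-1$ in type $A$, and order $q^f\pm1$ divisible by $\ell$ in type $C$. The character $\mathcal E$ has order $2$ on each factor of $T_2$.

(ii) $G'$ belongs to the same family as $G^F$, and $\chi$ is a quadratic unipotent character of $G'$ of defect zero.

(iii) The constituents of $R_L^G\lambda$ lie in $b$. The group $D=(T_1\times T_2)_\ell$ has centralizer $L$, and $(D,b_L)$ is a $b$-Brauer pair, where $b_L$ is the block of $\lambda$.

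(iv) The defect groups of $b$ are abelian if and only if $w_1,w_2<\ell$, and then $(D,b_L)$ is maximal.
\end{theorem}

We call $(w_1,w_2)$ the weight of $b$. It is denoted by $(M_1,M_2)$ in \cite{Sr}, and the correspondences of \cite[\S4]{Sr} preserve it. Put
\[
N(w_1,w_2)=(\mathbf Z_{\ell^a}\rtimes\mathbf Z_{2f})\wr S_{w_1}\ \times\ (\mathbf Z_{\ell^a}\rtimes\mathbf Z_{2f})\wr S_{w_2},
\]
where $\mathbf Z_{2f}$ acts faithfully.

\begin{lemma}\label{local}
Let $W=N_{G^F}(L,\lambda)/L^F$.

(i) We have $W\cong\mathbf Z_{2f}\wr S_{w_1}\times\mathbf Z_{2f}\wr S_{w_2}$ and $D\rtimes W\cong N(w_1,w_2)$. The character $\lambda$ extends to $N_{G^F}(L,\lambda)$.

(ii) For every proper $e$-split Levi subgroup $M$ of $L$, the function ${}^*R_M^L\lambda$ vanishes on $\ell$-regular elements.
\end{lemma}

\begin{proof}
(i) The stabilizer of $\lambda$ is $(C.\mathbf Z_{2f})\wr S_{w_1}\times(C.\mathbf Z_{2f})\wr S_{w_2}\times G'$, where $C$ is the cyclic torus. In the three cases of \eqref{groups}, $\mathbf Z_{2f}$ acts on $C_\ell$ through $\langle q\rangle$, $\langle-q\rangle$ and $\langle q,-1\rangle$ respectively, and each of these has order $2f$. An invariant linear character of $C$ extends to $C.\mathbf Z_{2f}$, and hence to the wreath product.

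(ii) By transitivity it suffices to treat $\chi$ and a maximal proper $e$-split Levi subgroup $M$ of the algebraic group underlying $G'$. The first factor of such an $M^F$ is a general linear or unitary group over an extension field, and $M$ is the centralizer of a scalar $z$ of order $\ell$ in that factor. The constituents of ${}^*R_M\chi$ lie in series labelled by $\ell'$-elements, so $z$ is in their kernels. For $\ell$-regular $g\in M^F$ the character formula gives ${}^*R_M\chi(g)={}^*R_M\chi(zg)=\chi(zg)=0$.
\end{proof}

\section{Kernels and traces}

From here to the end of Section 7, $G$, $q$ and $\ell\nmid q$ are arbitrary. For a quotient stack $\mathcal Y$ over $\overline{\mathbb F}_q$, let $\Sh(\mathcal Y)$ be the bounded constructible derived category with coefficients in $\cO$. We regard it as a stable $\infty$-category \cite{LZ}, in order to form pro-objects and limits.

Let $n_0$ be the largest divisor of $|G^F|$ prime to $q\ell$. Let $K$ be a product of Levi subgroups of $G$, with Borel subgroup $B=TU$. Let $\tT\to T$ be the $n_0$-th power isogeny, and put $\tB=\tT\ltimes U$ and $X=K/\tB$. The stack $X$ is a gerbe over $K/B$ for a finite $\ell'$-group, so it is smooth and proper. Using $\tB$ rather than $B$ lets us treat all $\ell'$-characters of the finite tori together.

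A \emph{$K$-stack} is a quotient stack with an action of $K$, such that the automorphism group of each point is an extension of a finite $\ell'$-group by a connected unipotent group. The category of \emph{kernels} from $S$ to $Z$ is $\cK(S,Z)=\Sh((Z\times S)/K)$. Kernels are composed by
\[
(c'c)(z',s)=R\Gamma_c\bigl(Z,\ c'(z',\cdot)\otimes c(\cdot,s)\bigr),
\]
and $\delta$ denotes the identity kernel. Put $\cH(Z)=\cK(X,Z)=\Sh(Z/\tB)$. This is a right module for the Hecke category $\cH_K=\cH(X)=\Sh(\tB\backslash K/\tB)$.

\begin{lemma}\label{adj}
Let $\beta\in\cK(S,X)$, and let $\beta^\vee\in\cK(X,S)$ be its Verdier dual as a $\tB$-equivariant sheaf on $S$. Then $\beta$ is left adjoint to $\beta^\vee$ in the bicategory of kernels. In particular
\[
\Hom(c,A\beta)=\Hom(c\beta^\vee,A)\qquad(c\in\cK(S,Z),\ A\in\cH(Z)).
\]
\end{lemma}

\begin{proof}
We have $A\beta=\pi_*(A\boxtimes\beta)$, where $\pi:(Z\times S)/\tB\to(Z\times S)/K$ is proper. The K\"unneth formula gives $A\boxtimes\beta=\mathcal Hom(\mathrm{pr}_S^*\beta^\vee,\mathrm{pr}_Z^!A)$, and the displayed formula follows. Both adjunctions used here are adjunctions of kernels. Indeed $\beta$ is the composite of pull-back along the proper map $X\times S\to S$ and of a kernel which is universally locally acyclic over $X$, and each of these is a left adjoint (cf.\ \cite[\S4]{HM}).
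\end{proof}

Let $\cK^\circ(S,Z)$ be the thick subcategory of $\cK(S,Z)$ generated by the kernels $A\beta$. These subcategories form a two-sided ideal, stable under transposition and Verdier duality. Call $c\in\Pro\cK(S,Z)$ \emph{negligible} if it has no nonzero map to an object of $\cK^\circ(S,Z)$. By Lemma \ref{adj} this means that $cA=0$ for all $A\in\cH(S)$. By transposition it also means that $\beta c=0$ for all $\beta\in\cK(Z,X)$. So the negligible objects form a two-sided ideal.

The inclusion $\Pro\cK^\circ\subset\Pro\cK$ has a left adjoint $c\mapsto\widehat c$, and the fibre of $c\to\widehat c$ is negligible. Hence the categories $\Pro\cK^\circ(S,Z)$ form a bicategory with identities $\widehat\delta$, and $c\mapsto\widehat c$ respects composition. We call the objects of $\Pro\cK^\circ(S,Z)$ \emph{morphisms} from $S$ to $Z$, and we omit the hats. A morphism which kills $\cH(S)$ is zero, since it is orthogonal to itself.

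For a thick subcategory $\cA\subset\cH(Z)$ stable under $\cH_K$, let $\cA(S)\subset\cK^\circ(S,Z)$ be the thick subcategory generated by the $A\beta$ with $A\in\cA$.

\begin{lemma}\label{lift}
(i) Suppose that a morphism $\iota:Z'\to Z$ induces an equivalence from $\cH(Z')$ onto $\cA\subset\cH(Z)$. Then it induces an equivalence $\cK^\circ(S,Z')\to\cA(S)$ for every $S$, and likewise on pro-objects. If $\cA=\cH(Z)$, then $\iota$ is invertible.

(ii) If $\cH(Z)=\langle\cA_1,\dots,\cA_r\rangle$ with each $\cA_j$ stable under $\cH_K$, then
\[
\Pro\cK^\circ(S,Z)=\langle\Pro\cA_1(S),\dots,\Pro\cA_r(S)\rangle,
\]
compatibly with composition on the right. A morphism which sends $\cH(S)$ into $\cA_j$ lies in $\Pro\cA_j(S)$.
\end{lemma}

\begin{proof}
By Lemma \ref{adj} we have $\Hom(A\beta,A'\beta')=\Hom(A(\beta\beta'^\vee),A')$, and $\beta\beta'^\vee\in\cH_K$. So full faithfulness and orthogonality pass from $\cH$ to the generators of $\cK^\circ$. A filtration of $A$ gives one of $A\beta$. These properties then pass to thick closures and to pro-objects.

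If $\cA=\cH(Z)$ in (i), there is $\jmath$ with $\iota\jmath\cong\delta$, and $\iota\jmath\iota\cong\iota$ gives $\jmath\iota\cong\delta$. For the last assertion of (ii), the other components of the morphism kill $\cH(S)$, so they are zero.
\end{proof}

Now suppose that $K$ and $B$ are $F$-stable. Base change by the $q$-th power automorphism of $\overline{\mathbb F}_q$ acts on $K$-stacks and kernels; we write $Z^{(q)}$ and $c^{(q)}$. The relative Frobenius $F:Z\to Z^{(q)}$ satisfies $F(gz)=F(g)F(z)$ and induces an equivalence on sheaves. For $c\in\cK(Z,Z^{(q)})$ put
\[
\Tr(c)=R\Gamma_c(Z,(F,1)^*c)\in D^b(\cO K^F).
\]
For a pro-object we take the homotopy limit in $D(\cO K^F)$. The functor $\Tr$ is exact. For $u:Z\to Z'$ and $v:Z'\to Z^{(q)}$ there is a natural isomorphism
\begin{equation}\label{cyc}
\Tr(vu)\cong\Tr(u^{(q)}v),
\end{equation}
since both sides are $R\Gamma_c$ of the sheaf $v(Fz,z')\otimes u(z',z)$ on $Z\times Z'$.

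By Lang's theorem, $D^b(\cO K^F)$ is the category of sheaves on $K$ which are equivariant for $F$-conjugation. An object $H\in\cH_K$ is equivariant for $F$-conjugation by $\tB$, and averaging it over $X$ gives an object $V_H\in D^b(\cO K^F)$. Let $\cV(K)$ be the thick subcategory generated by the $V_H$. Taking $H$ supported on one cell, we see that $\cV(K)$ contains $R\Gamma_c(X(w),\theta)$ for each Deligne--Lusztig variety $X(w)$ and each $\ell'$-character $\theta$ of $T^{wF}$. Hence it contains $R\Gamma_c(Y(w),k)$, where $Y(w)$ is the usual $T^{wF}$-covering of $X(w)$. By \cite[Th\'eor\`eme A]{BR} these complexes generate the perfect complexes of $kK^F$-modules. Therefore
\begin{equation}\label{gen}
(\cO/\ell^i)K^F\in\cV(K)\qquad(i\ge1).
\end{equation}
We say that $Z$ is \emph{finite} if $Z/B$ has finitely many points, all with connected automorphism groups.

\begin{lemma}\label{negl}
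If $Z$ is finite and $c\in\Pro\cK(Z,Z^{(q)})$ is negligible, then $\Tr(c)=0$. So a kernel and the morphism it defines have the same trace.
\end{lemma}

\begin{proof}
The complex $\Tr(c)$ is a limit of perfect complexes of $\cO$-modules, so it is derived $\ell$-complete. It therefore vanishes if it vanishes modulo $\ell$. By \eqref{gen} it suffices to show that the functor $\Tr(-)\otimes_{\cO K^F}V_H$ sends $c$ to the zero pro-object, for each $H\in\cH_K$. On a kernel $c'$ the value of this functor is
\[
R\Gamma_c\bigl((Z\times K)/\tB,\ c'(gFz,z)\otimes H(g)\bigr).
\]
Let $\tB\times\tB$ act on $Z\times K$ by $(b_1,b_2)(z,g)=(b_2z,b_1gF(b_2)^{-1})$. The sheaf $H$ descends to the quotient. The map $(Z\times K)/\tB\to(Z\times K)/(\tB\times\tB)$ is a base change of
\[
\rho:(Z^{(q)}\times Z)/\tB\longrightarrow Z^{(q)}/\tB\times Z/\tB .
\]
So our functor factors through $\rho_!\pi^*$, with $\pi$ as in Lemma \ref{adj}.

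Since $\rho$ is smooth, $\Hom(\rho_!\pi^*c,A\boxtimes\beta)$ is a shift of $\Hom(c,A\beta)$, which is zero. The target of $\rho$ has finitely many points, with component groups of order prime to $\ell$, so the sheaves $A\boxtimes\beta$ generate all sheaves on it. Thus $\rho_!\pi^*c=0$.
\end{proof}

\begin{definition}
A frame of $Z$ is a sequence of morphisms $\iota_j:Z_j\to Z$ which induce equivalences from the $\cH(Z_j)$ onto admissible subcategories $\cA_j$, with $\cH(Z)=\langle\cA_1,\dots,\cA_r\rangle$.
\end{definition}

\begin{lemma}\label{add}
Let $(\iota_j)$ be a frame, with $Z$ and all $Z_j$ finite. Let $c:Z\to Z^{(q)}$ and $c_j:Z_j\to Z_j^{(q)}$ be morphisms with $c\iota_j\cong\iota_j^{(q)}c_j$. Then $\Tr(c)\cong\bigoplus_j\Tr(c_j)$.
\end{lemma}

\begin{proof}
For any $g:Z\to Z_j$, formula \eqref{cyc} gives $\Tr(c\iota_jg)\cong\Tr(c_jg\iota_j)$.

Apply Lemma \ref{lift} to $\langle\cA_j^\perp,\cA_j\rangle$. The second component of $\delta$ gives a map $\iota_jp_j\to\delta$, which becomes an isomorphism on composing with $\iota_j$ on the right. So $p_j\iota_j\cong\delta$ and $\Tr(c\iota_jp_j)\cong\Tr(c_j)$.

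Let $\gamma$ be the cone of $\bigoplus_j\iota_jp_j\to\delta$. We must show that $\Tr(c\gamma)=0$. By Lemma \ref{lift}, $\gamma$ has a filtration whose $j$-th component has the form $\iota_jg_j$. The $j$-th component of $\gamma\iota_j\cong\bigoplus_{i\ne j}\iota_ip_i\iota_j[1]$ is zero, so $g_j\iota_j=0$. Hence $\Tr(c\iota_jg_j)=0$ for all $j$.
\end{proof}

\section{Intertwining kernels}

First take $K=G$. For $w$ in the Weyl group, let $\Delta_w,\nabla_w\in\cH_G$ be the $!$- and $*$-direct images of $\cO[l(w)]$ under the natural map $G/(\tT\ltimes(U\cap{}^wU))\to X\times X$. Then $\Delta_1=\nabla_1=\delta$, and $\Delta_w$ generates the sheaves extended by zero from the cell of $w$. We use the standard relations
\[
\Delta_w\Delta_{w'}\cong\Delta_{ww'}\ \text{ if } l(ww')=l(w)+l(w'),\qquad \Delta_w^{-1}\cong\nabla_{w^{-1}}.
\]
See \cite[\S3]{LY}. The rank one computation behind them is valid over $\cO$, because a nontrivial Kummer sheaf of order prime to $\ell$ has no cohomology on $\mathbb G_m$. The next proof uses the fact that the full twist behaves like a Serre functor \cite{BBM,GHMN}, together with an argument of \cite{BK}.

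\begin{lemma}\label{adm}
If all but one of the components of a semiorthogonal decomposition of $\cH_G$ are admissible, so is the remaining one.
\end{lemma}

\begin{proof}
Let $w_0$ be the longest element. We have $\Delta_{w_0}\nabla_w\cong\Delta_{w_0w}$, and the families $(\Delta_w)_{w\ne w_0}$ and $(\nabla_w)_{w\ne w_0}$ generate the same thick subcategory. So $\Delta_{w_0}^2$ carries $\delta^\perp$, which is generated by $(\nabla_w)_{w\ne1}$, onto ${}^\perp\delta$, which is generated by $(\Delta_w)_{w\ne1}$. By Lemma \ref{adj}, $A^\vee$ is, up to shift, both left and right adjoint to $A$. Putting $\mathbb S(A)=A\nabla_{w_0}^2$, we get
\[
\RHom(A,A')=0\iff A^\vee A'\in\delta^\perp\iff\RHom(A',\mathbb SA)=0.
\]
Let $\cA_i$ be the remaining component. Then $\cA_i=\cB^\perp$, where $\cB$ is generated by the semiorthogonal sequence of admissible subcategories $\cA_{i+1},\dots,\cA_r,\mathbb S^{-1}\cA_1,\dots,\mathbb S^{-1}\cA_{i-1}$. So $\cB$ is admissible, and the inclusion of $\cB^\perp$ has a left adjoint. It has a right adjoint because $\cB^\perp=\mathbb S({}^\perp\cB)$.
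\end{proof}

Let $L$ be a Levi subgroup of $G$, and let $P,P'$ be parabolic subgroups with Levi complement $L$. Take $K=G\times L$ and $Z_P=G/U_P$. This $K$-stack is finite, and $\cH(Z_P)=\cH_G$. Let $I_{P',P}:Z_P\to Z_{P'}$ be the constant sheaf on the correspondence $G/(U_P\cap U_{P'})$, shifted by $\dim U_P/(U_P\cap U_{P'})$. It acts on $\cH_G$ as convolution with some $\Delta_w$, so it is an invertible morphism by Lemma \ref{lift}. Composing correspondences gives
\begin{equation}\label{comp}
I_{P'',P'}I_{P',P}\cong I_{P'',P}\qquad\text{if }U_P\cap U_{P''}\subset U_{P'}.
\end{equation}
If $L$ is $F$-stable, then $Z_P^{(q)}=Z_{FP}$. In this case put
\[
Y_P=\{gU_P: g^{-1}F(g)\in U_PF(U_P)\},\qquad C_P=R\Gamma_c(Y_P,\cO)[\dim Y_P].
\]
The complex $C_P$ is perfect over $\cO G^F$ and over $\cO L^F$. Let $C_P^*$ be its $\cO$-dual.

\begin{lemma}\label{traces}
We have $\Tr(I_{FP,P})\cong C_P$ and $\Tr(I_{P,FP}^{-1})\cong C_P^*$.
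\end{lemma}

\begin{proof}
The first formula holds because the graph of $F$ meets the correspondence in $Y_P$.

For the second put $J=I_{P,FP}^{-1}$ and $r=\dim Y_P$. Let $Z^\natural$ be $Z_{FP}$ with $L$ acting through $F$. An object $V\in D^b(\cO L^F)$, seen as a sheaf on $L$, defines a kernel $\kappa_V:Z_{FP}\to Z^\natural$. It is supported on the pairs $(zl,z)$ with $l\in L$, and has value $V(l)$ there. Consider
\[
\tau:G/P\longrightarrow(Z^\natural\times Z_P)/K,\qquad gP\longmapsto(F(g)U_{FP},\,gU_P).
\]
This map is smooth, because the Lang map of $G$ is \'etale. Lang's theorem for $L$ gives, for every kernel $c:Z_P\to Z_{FP}$,
\begin{equation}\label{pair}
\Tr(c)\otimes_{\cO L^F}V\cong R\Gamma(G/P,\tau^*(\kappa_Vc)).
\end{equation}

If $V=V_H$ with $H\in\cH_L$, then $\kappa_V$ is of the form $A\beta$, where $A$ is $H$ extended by zero and $\beta$ is the unit of $\cH_G$. Indeed, the integral over $G/\tB$ is the convolution of these two sheaves, and the integral over the flag stack of $L$ is the averaging which defines $V_H$. So $\kappa_V\in\cK^\circ$ for all $V\in\cV(L)$.

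Right composition with $I_{P,FP}$ has a right adjoint $R$. It is obtained from right composition with $I_{FP,P}$ by replacing the $!$-direct image with the $*$-direct image, that is, by conjugating with Verdier duality. So $R$ preserves $\cK^\circ$. On $\cK^\circ$ it is adjoint to an equivalence, by the transpose of Lemma \ref{lift}(i). Hence $\kappa_VJ\cong R\kappa_V$, naturally in $V\in\cV(L)$.

Now $\kappa_VI_{FP,P}$ is the $!$-extension of $V[r]$ from the locus where the two parabolic subgroups have the same relative position as $(FP,P)$, and $R\kappa_V$ is the $*$-extension. The inverse image of this locus under $\tau$ is $Y_P/L^F$. By smooth base change, for $c=J$ the pro-object \eqref{pair} is constant with value $R\Gamma(Y_P/L^F,V)[r]$. By \eqref{gen} we may take $V=(\cO/\ell^i)L^F$, with its commuting action of $L^F$. The limit over $i$ gives $\Tr(J)\cong R\Gamma(Y_P,\cO)[r]$, which is $C_P^*$ by Poincar\'e duality.
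\end{proof}

Now fix two $F$-stable Levi subgroups $L$ and $M$, and take $K=M\times L$. Let $\mathcal S$ be the set of $x\in G$ such that $N_x=M\cap{}^xL$ contains a maximal torus of $G$, and let $\Omega=M\backslash\mathcal S/L$. For parabolic subgroups $P$ and $Q$ with Levi complements $L$ and $M$, define $K$-stacks
\begin{align*}
Z(Q,P)&=(G/U_Q\times G/U_P)/G=U_Q\backslash G/U_P,\\
Z_x(Q,P)&=\bigl(M/(M\cap{}^xU_P)\times L/(L\cap{}^{x^{-1}}U_Q)\bigr)/N_x.
\end{align*}
Then $\cH(Z(Q,P))=\cH_G$. The stack $Z(Q,P)$ is the disjoint union of the strata $\Sigma_x=U_Q\backslash QxP/U_P$ for $x\in\Omega$. Each $\Sigma_x$ is a gerbe over $Z_x(Q,P)$ for the connected unipotent group $U_Q\cap{}^xU_P$, so the two have the same sheaves. Up to canonical isomorphism $Z_x(Q,P)$ depends only on the class of $x$ in $\Omega$.

Both stacks have the form $(Z_1\times Z_2)/\Gamma$, where $\Gamma$ is $G$ or $N_x$, and each $Z_i$ is a variety of the type $Z_P$ for one of the groups $G$, $M$, $L$. Kernels $c_1,c_2$ between such factors give a kernel $c_1\boxtimes_\Gamma c_2$ between the quotients, by $!$-direct image from $\Gamma$-equivariant to $(\Gamma\times\Gamma)$-equivariant sheaves. This operation respects composition and identities.

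\begin{lemma}\label{glue}
The stacks $Z(Q,P)$ and $Z_x(Q,P)$ are finite, and $\boxtimes_\Gamma$ is well defined on morphisms. If $F(x)=x$ in the second case, and one of the $c_i$ is of the type $I_{FP,P}$, then
\[
\Tr(c_1\boxtimes_\Gamma c_2)\cong\Tr(c_1)\otimes_{\cO\Gamma^F}\Tr(c_2).
\]
\end{lemma}

\begin{proof}
For $A_i\in\cH(Z_i)$, let $A_1*A_2\in\cH((Z_1\times Z_2)/\Gamma)$ be the direct image of $A_1\boxtimes A_2$ along the flag stack of $\Gamma$. We claim that these objects generate.

For $Z(Q,P)$, finiteness is the Bruhat decomposition. The operation $*$ is convolution in $\cH_G$, and we may take $A_2$ to be the unit. For $Z_x(Q,P)$, stratify by the orbits of Borel subgroups of $M$ and $L$ on the two partial flag varieties. Each resulting stratum of $Z_x(Q,P)/\tB$ is a unipotent gerbe over the stack defining $\cH_{N_x}$, and the same holds without tildes. This proves finiteness. On sheaves extended by zero from one stratum, $*$ is convolution in $\cH_{N_x}$. This proves the claim.

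By base change, $(c_1\boxtimes_\Gamma c_2)(A_1*A_2)\cong(c_1A_1)*(c_2A_2)$. So $c_1\boxtimes_\Gamma c_2$ is negligible if $c_1$ or $c_2$ is. For kernels, the trace formula follows from the K\"unneth formula and Lang's theorem for the connected group $\Gamma$. It passes to limits because one factor is perfect over $\cO\Gamma^F$.
\end{proof}

Let $\fa_L$ be the real vector space spanned by the cocharacters of the centre of $L$. The roots outside $L$ cut it into chambers. A regular $\mu\in\fa_L$ defines a parabolic subgroup $P(\mu)$, whose radical has the roots $\alpha$ with $\alpha(\mu)>0$. Let $\fA_L$ be the set of regular elements of $\fa_L\otimes\mathbb C$.

A path in $\fA_L$ crosses the wall $\re\alpha=0$ \emph{positively} if $\alpha(\mu)$ passes the imaginary axis counterclockwise. The fundamental groupoid of $\fA_L$, based at the chambers, is generated by the positive crossings. Its relations identify positive minimal galleries with the same ends \cite{De,Sa}. By \eqref{comp} it is represented by the $I_{P',P}$. It is also represented by the $I_{M\cap{}^xP',M\cap{}^xP}$ for each $x\in\mathcal S$. The same holds with $L$ and $M$ exchanged.

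Thus, by Lemma \ref{glue}, a path $\gamma$ in $\fA_L\times\fA_M$ whose ends have regular real parts defines invertible morphisms
\[
I_\gamma:Z(Q,P)\to Z(Q',P'),\qquad I_{\gamma,x}:Z_x(Q,P)\to Z_x(Q',P').
\]
They induce equivalences on $\cH$, and up to isomorphism they depend only on the homotopy class of $\gamma$.

\section{Mutations}

Let $\varphi=q^{-1}F$, acting on cocharacters. Choose a Euclidean form on the cocharacters of a maximal torus which is invariant under the Weyl group and $\varphi$. For $x\in\Omega$ we get a bilinear form
\[
h_x(\mu,\nu)=-({}^x\mu,\nu)\qquad(\mu\in\fa_L\otimes\mathbb C,\ \nu\in\fa_M\otimes\mathbb C),
\]
and $h_{Fx}(\varphi\mu,\varphi\nu)=h_x(\mu,\nu)$. If $\mu,\nu$ are real and regular, then in $Z(P(\nu),P(\mu))$ we have
\begin{equation}\label{bruhat}
\Sigma_y\subset\overline{\Sigma_x},\ y\ne x\quad\Longrightarrow\quad h_y(\mu,\nu)<h_x(\mu,\nu).
\end{equation}
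Indeed, take $\nu$ dominant. A step down in the Bruhat order adds a positive multiple of a positive coroot $\alpha^\vee$ to ${}^x\mu$. We have $(\alpha^\vee,\nu)>0$ unless $\alpha$ is a root of $M$, and in that case the double coset does not change.

Let $\Xi$ be the set of distinct forms $h_x$. For $h\in\Xi$ let $Z_h(Q,P)$ be the disjoint union of the $Z_x(Q,P)$ with $h_x=h$, and define $I_{\gamma,h}$ accordingly. Let $\cU\subset\fA_L\times\fA_M$ be the open set where the forms in $\Xi$ take distinct values. A point $(\mu,\nu)$ is \emph{general} if $\re\mu$ and $\re\nu$ are regular and the numbers $\re h(\mu,\nu)$ are distinct. Put $P=P(\re\mu)$ and $Q=P(\re\nu)$. A \emph{frame at} such a point is an isomorphism class of frames
\[
\iota_h:Z_h(Q,P)\longrightarrow Z(Q,P)\qquad(h\in\Xi),
\]
ordered by increasing $\re h$.

Suppose that $\mu$ or $\nu$ is real, so that $\re h(\mu,\nu)=h(\re\mu,\re\nu)$. Then there is a \emph{standard frame}. On $Z_x(Q,P)$ it is pull-back to $\Sigma_x$, followed by extension by zero and the shift $[l_x]$. Here $l_x=\dim({}^xU_P\cap U_Q^-)$, where $U_Q^-$ is opposite to $U_Q$ with respect to $M$. Semiorthogonality follows from \eqref{bruhat}. The sheaves supported on a closed union of strata form an admissible subcategory. So by Lemma \ref{adm} the orthogonals of these subcategories, and then the components of the standard frame, are admissible.

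Let $\iota,\iota'$ be consecutive members of a frame, and let $\cA$ be the image of $\iota$. The \emph{left mutation} replaces $(\iota,\iota')$ by $(\iota'',\iota)$, where $\iota''$ is the first component of $\iota'$ for $\langle\cA^\perp,\cA\rangle$. By Lemmas \ref{lift} and \ref{adm} the result is again a frame. Right mutation is the inverse operation. By Lemma \ref{lift} these are the usual mutations in the categories $\Pro\cK^\circ(S,Z(Q,P))$, so they satisfy the braid relations \cite{BK}.

Now let $\gamma$ be a path in $\cU$ between general points. The values of the forms $h$ describe a braid in $\mathbb C$. We \emph{transport} a frame along $\gamma$ by performing two operations.
\begin{itemize}
\item Mutate according to the braid, a counterclockwise exchange of neighbouring points being a left mutation.
\item Replace each $\iota_h$ by $I_\gamma\iota_hI_{\gamma,h}^{-1}$.
\end{itemize}
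The two operations commute. So transport is compatible with composition of paths and depends only on the homotopy class of $\gamma$.

\begin{lemma}\label{slice}
Transport along a path on which $\nu$ is real and constant takes the standard frame to the standard frame. The same holds if $\mu$ is real and constant.
\end{lemma}

\begin{proof}
By symmetry we may fix $\nu$. While $\re\mu$ stays in one chamber, two points $h$ exchange real parts only when their strata are incomparable, by \eqref{bruhat}. Their components are then orthogonal in both directions, and the mutation just interchanges them.

It remains to cross an open face of a chamber, lying in a wall $\alpha=0$. The set of $\mu\in\fA_L$ with real part in this face has two convex components, according to the sign of $\operatorname{Im}\alpha(\mu)$. The conditions defining $\cU$ remove subsets of real codimension at least two from each. So it suffices to check one positive crossing from $P$ to $P'$, for each ordered pair of adjacent chambers. We take
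\[
\mu(t)=\mu_0+\varepsilon e^{it}\mu_1,\qquad 0\le t\le\pi,
\]
where $\mu_0$ is generic in the face, $\mu_1$ is real and points into the chamber of $P$, and $\varepsilon$ is small. The points $h$ fall into clusters according to $h(\mu_0,\nu)$, and each cluster makes a counterclockwise half turn.

Number the members of one cluster $1,\dots,r$ in their initial order. Let $\iota_j$ and $\iota'_j$ be the corresponding members of the standard frames for $P$ and $P'$. Let $\cC_j$ and $\cC'_j$ be the subcategories generated by the images of $\iota_1,\dots,\iota_j$ and of $\iota'_1,\dots,\iota'_j$. The half turn replaces $\iota_j$ by its projection $\widetilde\iota_j$ to $\cC_j\cap\cC_{j-1}^\perp$. Write $I$ and $I_j$ for the intertwining kernels on $Z$ and $Z_j$. We must show that
\begin{equation}\label{wall}
I\widetilde\iota_j\cong\iota'_jI_j.
\end{equation}

Let $P_0\supset P,P'$ be the parabolic subgroup defined by $\mu_0$, let $L_0\supset L$ be its Levi complement, and put $V=U_{P'}\cap L_0$. The stalk of $IA$ at $y\in\mathcal S$ is $R\Gamma_c(yV,A)[\dim V]$. The set $yV$ lies in $QyP_0$, so it meets only strata in the cluster of $y$. A cocharacter of the centre of $L$ contracts $V$ to $1$, and its conjugate by $y$ lies in $M$. Hence $QyP\subset\overline{QyvP}$ for all $v\in V$. Moreover $yv\in QyP$ if and only if $v\in{}^{y^{-1}}Q$; this is the usual description of the attracting set of $yP$ in the orbit $QyP/P$. With \eqref{bruhat} this shows that $I\cC_j\subset\cC'_j$, and that there is no contribution between distinct $x,y$ with $h_x=h_y$.

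Let $\rho_j$ be the kernel of restriction to the $j$-th union of strata of $Z(Q,P')$, normalized so that $\rho_j\iota'_j\cong\delta$. It kills $\cC'_{j-1}$. By the last paragraph $QxP\cap QxP'=Qx(P\cap P')$. So on $Z_x$ the kernel $\rho_jI\iota_j$ comes from the constant sheaf on a unipotent gerbe over the correspondence which defines $I_j$.

To find the shift, let $v_+,v_0,v_-$ be the dimensions of the intersections of ${}^xV$ with $U_Q$, $M$, $U_Q^-$. The integral over ${}^xV\cap U_Q$ contributes $[-2v_+]$. In passing from $P$ to $P'$, the number $l_x$ increases by $v_--v_+$. The total shift is therefore
\[
(v_++v_0+v_-)-2v_+-(v_--v_+)=v_0,
\]
which is the shift in $I_j$. Thus $\rho_jI\iota_j\cong I_j$.

Since $I$ and the $I_j$ are equivalences on $\cH$, induction on $j$ now gives $I\cC_j=\cC'_j$. So the image of $I\widetilde\iota_j$ is $\cC'_j\cap(\cC'_{j-1})^\perp$. This is the image of $\iota'_j$, because the cluster has the reverse order for $P'$. By Lemma \ref{lift} we have $I\widetilde\iota_j\cong\iota'_j\rho_jI\widetilde\iota_j$. Finally $\rho_jI$ kills $\cC_{j-1}$, so $\rho_jI\widetilde\iota_j\cong\rho_jI\iota_j\cong I_j$. This proves \eqref{wall}.
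\end{proof}

Applying $(q)$ to a frame at $(\mu,\nu)$, and relabelling $h_x$ as $h_{Fx}$, gives a frame at $(\varphi\mu,\varphi\nu)$. This Frobenius twist commutes with transport and preserves standard frames.

\begin{theorem}\label{flat}
One can choose a frame at every general point so that the choices are compatible with transport along all paths in $\cU$, and with the Frobenius twist.
\end{theorem}

\begin{proof}
Over a dense Zariski open set $\fA^\circ\subset\fA_M$, the projection $\cU\to\fA_M$ is a locally trivial fibration. Its fibres are complements of complex hyperplane arrangements, so they are connected. Let $\cU^\circ$ be the inverse image of $\fA^\circ$. Real points are Zariski dense, so we can choose a real general point $(\mu_0,\nu_0)\in\cU^\circ$ such that $(\varphi\mu_0,\nu_0)$ is also general.

The slice $\mu=\mu_0$ of $\cU^\circ$ projects isomorphically onto a dense Zariski open subset of $\fA^\circ$. So its fundamental group maps onto $\pi_1(\fA^\circ)$. By the exact sequence of the fibration, $\pi_1(\cU^\circ)$ is generated by loops in the two slices $\mu=\mu_0$ and $\nu=\nu_0$. The same then holds for its quotient $\pi_1(\cU)$.

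By Lemma \ref{slice}, $\pi_1(\cU)$ fixes the standard frame at $(\mu_0,\nu_0)$. We transport this frame to all general points. Passing through $(\varphi\mu_0,\nu_0)$ along two slices, we see that the frame at $(\varphi\mu_0,\varphi\nu_0)$ is standard. So our family agrees with its Frobenius twist at one point, and hence everywhere.
\end{proof}

From now on we use these frames. We need their behaviour near points outside $\cU$.

\begin{lemma}\label{collide}
Let $(\mu,\nu)$ be a point such that $\re\mu$ and $\re\nu$ are regular, and such that distinct values among the $h(\mu,\nu)$ have distinct real parts. Then the morphisms $\iota_h$ are the same at all general points near $(\mu,\nu)$. If $h\ne h'$ and $h(\mu,\nu)=h'(\mu,\nu)$, the images of $\iota_h$ and $\iota_{h'}$ are orthogonal in both directions.
\end{lemma}

\begin{proof}
First we observe that a sequence $\cA_1,\dots,\cA_r$ which is fixed by the full twist is completely orthogonal. Work in the category it generates. The half twist gives $\cB_r,\dots,\cB_1$, where $\cB_j$ is the right orthogonal of the $\cA_i$ with $i\ne j$. Applying this description a second time, we get $\Hom(\cB_j,\cA_i)=0$ for $i\ne j$. If $\cA_1,\dots,\cA_{j-1}$ are orthogonal to all other components, then $\cB_j=\cA_j$, and so $\cA_j$ is also orthogonal to all the others. The observation follows by induction.

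Near $(\mu,\nu)$ the parabolic subgroups are constant. So transport consists of mutations inside the clusters of forms with the same value at $(\mu,\nu)$, and it suffices to prove the orthogonality at one nearby point. Choose $\mu',\nu'$ such that the numbers $h(\mu',\nu')$ are distinct. For $0<|s|\ll|t|\ll1$ consider
\[
h(\mu+s\mu',\nu+t\nu')=h(\mu,\nu)+t\,h(\mu,\nu')+s\,h(\mu',\nu+t\nu').
\]
The coefficients of $s$ are distinct, so these points lie in $\cU$. Divide each cluster into subclusters according to $h(\mu,\nu')$.

When $s$ goes once round a circle, each subcluster makes a full twist. By Theorem \ref{flat} the frame is unchanged, so each subcluster is completely orthogonal. When $t$ goes once round a circle, the subclusters of each cluster make a full twist about each other, up to braids inside the subclusters. Applying the observation to the categories generated by the subclusters completes the proof.
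\end{proof}

\section{The Mackey formula}

Let $d\ge1$ and $\zeta=e^{2\pi i/d}$. An $F$-stable Levi subgroup $L$ is $d$-split in the sense of \cite{BMM} if and only if $\fA_L$ contains a vector $\mu$ with $\varphi\mu=\zeta\mu$. After multiplying $\mu$ by a scalar we may assume that $\re\mu$ is regular. We then say that the parabolic subgroup $P=P(\re\mu)$ is \emph{$d$-periodic} (compare \cite{BM,DM}). Write
\[
\cR^G_{L\subset P}=C_P\otimes_{\cO L^F}-,\qquad{}^*\cR^G_{L\subset P}=C_P^*\otimes_{\cO G^F}-.
\]
These functors are adjoint on both sides. On characters they induce Lusztig induction and restriction, up to sign.

\begin{theorem}\label{mackey}
Let $L$ and $M$ be $d$-split Levi subgroups of $G$, with $d$-periodic parabolic subgroups $P$ and $Q$. Then
\[
{}^*\cR^G_{M\subset Q}\circ\cR^G_{L\subset P}\ \cong\bigoplus_{x\in M^F\backslash\mathcal S^F/L^F}\cR^M_{N_x\subset M\cap{}^xP}\circ{}^*\cR^{{}^xL}_{N_x\subset Q\cap{}^xL}\circ\operatorname{ad}x
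\]
in the derived category of $(\cO M^F,\cO L^F)$-bimodules. The parabolic subgroups on the right are $d$-periodic.
\end{theorem}

\begin{proof}
Write $P=P(\re\mu)$ with $\varphi\mu=\zeta\mu$. Taking a complex conjugate, write $Q=P(\re\nu)$ with $\varphi\nu=\zeta^{-1}\nu$. The vectors ${}^x\mu$ and $\overline\nu$ prove the last assertion. After multiplying $\mu$ by a scalar near $1$, we may assume that Lemma \ref{collide} applies to $u=(\mu,\nu)$. It then also applies to $\varphi u$.

Group the forms $h$ into clusters according to their value at $u$. Let $Z_j$ be the disjoint union of the $Z_h(Q,P)$ in the $j$-th cluster, and let $\iota_j$ be the sum of the corresponding $\iota_h$ near $u$. By Lemma \ref{collide}, $(\iota_j)$ is a frame. Each cluster is $F$-stable, since
\[
h_x(\mu,\nu)=h_{Fx}(\zeta\mu,\zeta^{-1}\nu)=h_{Fx}(\mu,\nu).
\]
So by Theorem \ref{flat} the corresponding frame near $\varphi u$ is $(\iota_j^{(q)})$.

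We compute this frame in a second way. Let $(\mu',\nu')$ be a general point near $u$, and let
\[
\gamma(t)=(e^{it}\mu',e^{-it}\nu'),\qquad0\le t\le\arg\zeta,
\]
where $\arg\zeta\in[0,\pi]$. This path ends near $\varphi u$. All the forms $h$ are constant on it, so no mutation takes place. Its first coordinate crosses each wall at most once, and positively. Its second coordinate crosses each wall at most once, and negatively. Hence
\[
c:=I_\gamma=I_{Q,FQ}^{-1}\boxtimes_GI_{FP,P},
\]
and the analogous formula holds for each $I_{\gamma,x}$. Let $c_j$ be the sum of the $I_{\gamma,x}$ over the $j$-th cluster. Theorem \ref{flat} and Lemma \ref{collide} give $c\iota_j\cong\iota_j^{(q)}c_j$. By Lemma \ref{add},
\[
\Tr(c)\cong\bigoplus_j\Tr(c_j).
\]

By Lemmas \ref{traces} and \ref{glue}, the left side is $C_Q^*\otimes_{\cO G^F}C_P$. The morphism $c_j$ preserves the label $x\in\Omega$, while Frobenius sends it to $Fx$. So only $\Omega^F$ contributes to the right side. The groups $N_x$ are connected, so $\Omega^F=M^F\backslash\mathcal S^F/L^F$ by Lang's theorem. For $x\in\mathcal S^F$, the same two lemmas identify $\Tr(I_{\gamma,x})$ with the summand in the statement.
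\end{proof}

\section{Derived equivalences}

Let $L$ be $d$-split and $P$ be $d$-periodic. Let $b_L$ be a block of $\cO L^F$ whose defect group $D$ is central in $L^F$. Let $\lambda$ be its irreducible character which is trivial on $D$, and let $\Pi$ be its projective indecomposable module. Then $\End(\Pi)=\cO D$. We assume:
\begin{equation}\label{cusp}
\begin{gathered}
{}^*R^L_M\lambda\text{ vanishes on $\ell$-regular elements,}\\
\text{for every proper $d$-split Levi subgroup $M$ of $L$.}
\end{gathered}
\end{equation}
This concerns only Euler characteristics. We first show that the complexes themselves vanish.

\begin{lemma}\label{vanish}
We have ${}^*\cR^L_{M\subset Q}\Pi=0$ for every proper $d$-split Levi subgroup $M$ of $L$ and every $d$-periodic $Q$.
\end{lemma}

\begin{proof}
Take a counterexample with $M$ minimal, and write $\cR=\cR^L_{M\subset Q}$. By Nakayama's lemma, $A={}^*\cR(k\otimes\Pi)$ is a nonzero perfect complex of $kM^F$-modules.

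Suppose that $Q$ is defined by $\nu$, and that $Q'$ is a proper $d$-periodic parabolic subgroup of $M$ defined by $\nu'$. Then $Q'U_Q$ is defined by $\nu+\varepsilon\nu'$, so it is $d$-periodic. By transitivity and minimality, restriction along $Q'$ kills $A$. Theorem \ref{mackey} for $L$ now shows that ${}^*\cR\cR A$ is a direct sum of conjugates of $A$.

This complex has the direct summand
\[
{}^*\cR(b_L\cR A)\cong A\otimes_{kD}\RHom(k\otimes\Pi,\cR A)\cong A\otimes_{kD}\RHom(A,A).
\]
The ring $kD$ is local, so the top cohomological degree of the tensor product is the sum of the top degrees of its factors. It cannot exceed the top degree of $A$. Hence $\Hom(A,A[i])=0$ for $i>0$. Since $A$ is perfect over a symmetric algebra, duality gives the same for $i<0$.

Thus $\sum_i(-1)^i\dim\Hom(A,A[i])=\dim\End(A)>0$. But by \eqref{cusp} the class of $A$ in the Grothendieck group of $kM^F$-modules is zero, so this sum is zero. This is a contradiction.
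\end{proof}

The identification of $E$ below follows Puig's treatment of blocks with normal defect group \cite{Pu}, and the last step is Rickard's argument \cite[\S2]{Ri}.

\begin{theorem}\label{tilt}
Assume \eqref{cusp}. Put $\cT=\cR^G_{L\subset P}\Pi$ and $W=N_{G^F}(L,b_L)/L^F$.

(i) We have $\Hom(\cT,\cT[i])=0$ for all $i\ne0$.

(ii) Suppose that $W$ is an $\ell'$-group acting faithfully on $D$. Then $\cT$ is a tilting complex for a block $b$ of $\cO G^F$, and $\End(\cT)$ is a twisted group algebra $\cO_\alpha[D\rtimes W]$ with $\alpha\in H^2(W,k^\times)$.
\end{theorem}

\begin{proof}
By Theorem \ref{mackey} and Lemma \ref{vanish},
\[
\RHom(\cT,\cT)\cong\bigoplus_{x\in W}\Hom_{L^F}(\Pi,{}^x\Pi)
\]
as complexes of $\cO D$-bimodules. This proves (i). It also shows that $E=\End(\cT)$ has a basis $(a_x)_{x\in W}$ over $\cO D$ with $a_xz={}^xz\,a_x$ for $z\in D$.

Assume the hypothesis of (ii). Then $E$ is a permutation module for $D\times D$, and the stabilizers $D_x=\{({}^xz,z):z\in D\}$ are distinct subgroups of the same order. So the Brauer quotient $E(D_x)$ is $kDa_x$, and $E(D_1)=kD$ as an algebra. The summands $\cO Da_x$ are indecomposable and pairwise non-isomorphic. Hence a bimodule endomorphism of $E$ is invertible if it is invertible on every $E(D_x)$.

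Multiplication induces maps $E(D_x)\times E(D_y)\to E(D_{xy})$. So an element of the centralizer $E^D$ is a unit if its image in $kD$ is a unit. In particular $E^D$ is local, with residue field $k$.

The algebra $E$ is symmetric, by (i) and duality for perfect complexes over $\cO G^F$. Its form induces a perfect pairing between $E(D_x)$ and $E(D_{x^{-1}})$, which factors through the product in $E(D_1)=kD$. If the image of $a_xa_{x^{-1}}$ were not a unit, it would be killed by the socle of $kD$, and the pairing would be degenerate. So every $a_x$ is a unit.

The union of the sets $(E^D)^\times a_x$ is therefore a group. It is an extension of $W$ by $k^\times\times(1+J(E^D))$, and the second factor is a pro-$\ell$ group. By the Schur--Zassenhaus theorem we can multiply the $a_x$ by units of $E^D$ so that $a_xa_y=\alpha(x,y)a_{xy}$, with $\alpha(x,y)\in k^\times\subset\cO^\times$. They still form a basis, by the criterion above. Thus $E\cong\cO_\alpha[D\rtimes W]$.

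By (i), $E$ is the derived endomorphism algebra of $\cT$. So $\cT$ is a complex of $(\cO G^F,E)$-bimodules, with the given action of $D$. It is perfect over $\cO D$. It is then perfect over $E$, since $\ell\nmid|W|$ makes it a summand of $\cT\otimes_{\cO D}E$.

Both algebras are symmetric, so the functor $\cT\otimes_E-:D^b(E)\to D^b(\cO G^F)$ has isomorphic left and right adjoints. It is fully faithful by (i). Hence its image is a direct factor of $D^b(\cO G^F)$. The centre of $E$ lies in the local ring $E^D$, so this factor is a single block.
\end{proof}

The equivalence sends $E\otimes_{\cO D}\cO=\cO_\alpha W$ to a complex with character $\pm R_L^G\lambda$. So $b$ is the block containing the constituents of $R_L^G\lambda$. Up to sign, their multiplicities are the degrees of the irreducible characters of $\cO_\alpha W$.

\begin{corollary}\label{unip}
Suppose that $\ell$ is odd and good for $G$, that it does not divide the number of components of the centre of $G$ or of its dual, and that $\ell\ne3$ if $G^F$ has a component of type ${}^3D_4$. Let $e$ be the order of $q$ modulo $\ell$. Let $b$ be the unipotent block attached to a unipotent $e$-cuspidal pair $(L,\lambda)$. If $b$ has abelian defect groups, then it is derived equivalent to $\cO[Z(L)^F_\ell\rtimes W_G(L,\lambda)]$.
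\end{corollary}

\begin{proof}
Put $D=Z(L)^F_\ell$. By \cite[\S\S2, 4]{CE1}, $L$ is the connected centralizer of $D$ and $L^F=C_{G^F}(D)$. Moreover the block $b_L$ of $\lambda$ has defect group $D$, and $(D,b_L)$ is a $b$-Brauer pair. Since $b$ has abelian defect groups, this pair is maximal. So $W=W_G(L,\lambda)$ is the inertial quotient, which is an $\ell'$-group acting faithfully on $D$.

Theorem \ref{tilt} now applies with $d=e$. By \cite[Theorem 3.2]{BMM}, the multiplicities in $R_L^G\lambda$ are, up to sign, the degrees of the irreducible characters of $W$. So $\cO_\alpha W$ has a representation of degree one, and $\alpha$ is trivial.
\end{proof}

If $\lambda$ extends to $N_{G^F}(L,\lambda)$, the algebra in the corollary is Morita equivalent to the Brauer correspondent of $b$ \cite{Pu}. This is the case for principal blocks, where $\lambda=1$. It is also the case for all unipotent blocks of general linear, unitary and symplectic groups, as in Lemma \ref{local}(i).

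\section{Correspondences between blocks}

We need one more lemma, to remove the cocycle for quadratic unipotent blocks.

\begin{lemma}\label{cocycle}
Let $W$ be an $\ell'$-group which is a product of groups $\mathbf Z_r\wr S_w$. If $\overline k_\alpha W$ has $|\Irr(W)|$ simple modules, then $\alpha$ is trivial in $H^2(W,\overline k^\times)$.
\end{lemma}

\begin{proof}
The hypothesis says that every class of $W$ is $\alpha$-regular. So commuting elements have commuting lifts to the central extension defined by $\alpha$. Each factor of $W$ has generators $t,s_1,\dots,s_{w-1}$, with the relations $t^r=s_j^2=(s_js_{j+1})^3=1$. All the remaining defining relations of $W$, including $[t,s_1ts_1]=1$, say that two elements commute.

Rescale the lifts so that $t^r=s_j^2=1$. The scalar $(s_js_{j+1})^3$ is then conjugate to its inverse, so it is $\pm1$. Changing the signs of $s_2,s_3,\dots$ in turn makes it $1$. The lifts now split the extension.
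\end{proof}

\begin{theorem}\label{main}
Let $q$ and $\ell$ be odd, with $\ell\nmid q$, and let $e$ be the order of $q$ modulo $\ell$. Let $B$ be a quadratic unipotent block of $GL(n,q)$ with $e$ even, or of $U(n,q)$ with $e\not\equiv2\pmod4$. Let $b$ be a quadratic unipotent block of $Sp(2m,q)$ of the same weight $(w_1,w_2)$, for example the block which corresponds to $B$ in \cite{Sr}. Suppose that their defect groups are abelian, that is, $w_1,w_2<\ell$.

Then $B$ and $b$ are derived equivalent over $\cO$. Each is derived equivalent to $\cO N(w_1,w_2)$ and to its Brauer correspondent. The resulting perfect isometry matches the quadratic unipotent characters of $B$ with those of $b$, up to sign.
\end{theorem}

\begin{proof}
Consider either block, with $(L,\lambda)$, $D$ and $W$ as in Section 2. Since $2f$ divides $\ell-1$ and $w_1,w_2<\ell$, the group $W$ is an $\ell'$-group. By Lemma \ref{local}, it acts faithfully on $D$, and \eqref{cusp} holds with $d=e$. So by Theorem \ref{tilt} the block is derived equivalent to $\cO_\alpha[D\rtimes W]$.

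Since $\lambda$ extends to its stabilizer, the Brauer correspondent is Morita equivalent to $\cO[D\rtimes W]=\cO N(w_1,w_2)$. The blockwise Alperin weight conjecture holds for odd $\ell$ and odd $q$ in general linear groups \cite{AF}, unitary groups \cite{An}, and $Sp(2m,q)$ with $m\ge2$ \cite[Theorem 1.3]{FLZ}. It also holds for $m\le1$, where the defect groups are cyclic. For abelian defect groups it says that a block and its Brauer correspondent have equally many simple modules.

This number is a derived invariant, so $\overline k_\alpha W$ has $|\Irr(W)|$ simple modules. By Lemma \ref{cocycle}, $\alpha$ is trivial once $\cO$ is large enough. This gives the equivalences.

For $\theta\in\Irr(D)$, regarded as a linear character of $L^F$, the induced isometry sends $\operatorname{Ind}_D^{D\rtimes W}\theta$ to $\pm R_L^G(\theta\lambda)$. The constituents of the latter are quadratic unipotent if $\theta=1$. Otherwise their Lusztig series has a label of order divisible by $\ell$. So in both blocks the quadratic unipotent characters correspond to the characters of $N(w_1,w_2)$ which are trivial on $D$.
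\end{proof}

\begin{corollary}\label{broue}
Let $q$ be any prime power and $\ell$ an odd prime not dividing $q$. Every $\ell$-block of $U(n,q)$ or $Sp(2m,q)$ with abelian defect groups is derived equivalent over $\cO$ to its Brauer correspondent.
\end{corollary}

\begin{proof}
Let $s$ be the semisimple $\ell'$-element which labels the block. We choose an $F$-stable Levi subgroup of the dual group which contains the centralizer of $s$. In the unitary case we take the centralizer itself. In the symplectic case we take the product of the general linear groups belonging to the eigenvalues other than $\pm1$, and of the classical group belonging to the eigenvalues $\pm1$.

By \cite{BR}, the block is Morita equivalent to a block of the dual Levi subgroup. By \cite{BDR} and \cite{Ru}, the two blocks have isomorphic defect groups and Morita equivalent Brauer correspondents. Up to twisting by a linear character, the second block is a tensor product of unipotent blocks of general linear and unitary groups, and of at most one block of a symplectic group. That block is quadratic unipotent if $q$ is odd, and unipotent if $q$ is even. Each factor is derived equivalent to its Brauer correspondent, by Corollary \ref{unip} and the remark following it, or by the proof of Theorem \ref{main}.
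\end{proof}

\noindent{\bf Example.} Let $\ell$ divide $q^2+1$, with $\ell^a>5$. The principal blocks of $GL(4,q)$ and $Sp(4,q)$ have weight $(1,0)$ and correspond to each other. Both Brauer trees are lines with four edges. The exceptional vertex is at an end for $GL(4,q)$. For $Sp(4,q)$ it lies between the Steinberg character and the cuspidal unipotent character. So Theorem \ref{main} cannot be strengthened to a Morita equivalence.

\medskip\noindent{\bf Remark.} Srinivasan's correspondence is also defined when some $w_i\ge\ell$. Theorem \ref{mackey} and Theorem \ref{tilt}(i) still hold there, but we do not know whether the blocks are derived equivalent. In the abelian case we have not shown that our equivalences are splendid. Nor have we compared our bijection of quadratic unipotent characters with the combinatorial labelling of \cite{Sr}.

\begin{thebibliography}{GHMN}

\bibitem[AF]{AF} J.~Alperin and P.~Fong, Weights for symmetric and general linear groups, J. Algebra 131 (1990).

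\bibitem[An]{An} J.~An, Weights for classical groups, Trans. Amer. Math. Soc. 342 (1994).

\bibitem[BBM]{BBM} A.~Beilinson, R.~Bezrukavnikov and I.~Mirkovi\'c, Tilting exercises, Mosc. Math. J. 4 (2004).

\bibitem[BK]{BK} A.~Bondal and M.~Kapranov, Representable functors, Serre functors, and mutations, Math. USSR Izv. 35 (1990).

\bibitem[BDR]{BDR} C.~Bonnaf\'e, J.-F.~Dat and R.~Rouquier, Derived categories and Deligne--Lusztig varieties II, Ann. of Math. 185 (2017).

\bibitem[BR]{BR} C.~Bonnaf\'e and R.~Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, Publ. Math. IH\'ES 97 (2003).

\bibitem[Br]{Br} M.~Brou\'e, Isom\'etries parfaites, types de blocs, cat\'egories d\'eriv\'ees, Ast\'erisque 181--182 (1990).

\bibitem[BMM]{BMM} M.~Brou\'e, G.~Malle and J.~Michel, Generic blocks of finite reductive groups, Ast\'erisque 212 (1993).

\bibitem[BM]{BM} M.~Brou\'e and J.~Michel, Sur certains \'el\'ements r\'eguliers des groupes de Weyl et les vari\'et\'es de Deligne--Lusztig associ\'ees, Progr. Math. 141 (1997).

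\bibitem[CE1]{CE1} M.~Cabanes and M.~Enguehard, On unipotent blocks and their ordinary characters, Invent. Math. 117 (1994).

\bibitem[CE2]{CE2} M.~Cabanes and M.~Enguehard, On blocks of finite reductive groups and twisted induction, Adv. Math. 145 (1999).

\bibitem[CR]{CR} J.~Chuang and R.~Rouquier, Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification, Ann. of Math. 167 (2008).

\bibitem[De]{De} P.~Deligne, Les immeubles des groupes de tresses g\'en\'eralis\'es, Invent. Math. 17 (1972).

\bibitem[DM]{DM} F.~Digne and J.~Michel, Parabolic Deligne--Lusztig varieties, Adv. Math. 257 (2014).

\bibitem[DR]{DR} O.~Dudas and R.~Rouquier, Coxeter orbits and Brauer trees III, J. Amer. Math. Soc. 27 (2014).

\bibitem[DVV1]{DVV1} O.~Dudas, M.~Varagnolo and E.~Vasserot, Categorical actions on unipotent representations of finite unitary groups, Publ. Math. IH\'ES 129 (2019).

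\bibitem[DVV2]{DVV2} O.~Dudas, M.~Varagnolo and E.~Vasserot, Categorical actions on unipotent representations of finite classical groups, arXiv:1603.00742.

\bibitem[E1]{E1} A.~Eteve, Free monodromic Hecke categories and their categorical traces, arXiv:2412.13323.

\bibitem[E2]{E2} A.~Eteve, On the Brou\'e--Digne--Michel conjectures: disjointness of the cohomology groups, arXiv:2611.16017.

\bibitem[FLZ]{FLZ} Z.~Feng, Z.~Li and J.~Zhang, On the inductive blockwise Alperin weight condition for classical groups, J. Algebra 537 (2019); numbering as in arXiv:1901.02803.

\bibitem[FS1]{FS1} P.~Fong and B.~Srinivasan, The blocks of finite general linear and unitary groups, Invent. Math. 69 (1982).

\bibitem[FS2]{FS2} P.~Fong and B.~Srinivasan, The blocks of finite classical groups, J. Reine Angew. Math. 396 (1989).

\bibitem[GRV]{GRV} D.~Gaitsgory, N.~Rozenblyum and Y.~Varshavsky, Applications of (higher) categorical trace II: Deligne--Lusztig theory, arXiv:2603.26957.

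\bibitem[GHMN]{GHMN} E.~Gorsky, M.~Hogancamp, A.~Mellit and K.~Nakagane, Serre duality for Khovanov--Rozansky homology, Selecta Math. 25 (2019).

\bibitem[HM]{HM} C.~Heyer and L.~Mann, 6-functor formalisms and smooth representations, arXiv:2410.13038.

\bibitem[KM]{KM} R.~Kessar and G.~Malle, Lusztig induction and $\ell$-blocks of finite reductive groups, Pacific J. Math. 279 (2015).

\bibitem[LLZ]{LLZ} P.~Li, Y.~Liu and J.~Zhang, Categorical actions and derived equivalences for finite odd-dimensional orthogonal groups, arXiv:2111.03698.

\bibitem[LZ]{LZ} Y.~Liu and W.~Zheng, Enhanced six operations and base change theorem for higher Artin stacks, arXiv:1211.5948.

\bibitem[Li]{Li} M.~Livesey, On Rouquier blocks for finite classical groups at linear primes, arXiv:1210.2225.

\bibitem[LY]{LY} G.~Lusztig and Z.~Yun, Endoscopy for Hecke categories, character sheaves and representations, Forum Math. Pi 8 (2020).

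\bibitem[Pu]{Pu} L.~Puig, Pointed groups and construction of modules, J. Algebra 116 (1988).

\bibitem[Ri]{Ri} J.~Rickard, Splendid equivalences: derived categories and permutation modules, Proc. London Math. Soc. 72 (1996).

\bibitem[Ro]{Ro} R.~Rouquier, Modular representations of finite groups and Lie theory, arXiv:2202.08451.

\bibitem[Ru]{Ru} L.~Ruhstorfer, Derived equivalences and equivariant Jordan decomposition, arXiv:2010.04468.

\bibitem[Sa]{Sa} M.~Salvetti, Topology of the complement of real hyperplanes in $\mathbb C^N$, Invent. Math. 88 (1987).

\bibitem[SS]{SS} F.~Sanda and Y.~Shamoto, An analogue of Dubrovin's conjecture, arXiv:1705.05989.

\bibitem[Se]{Se} P.~Seidel, Fukaya categories and Picard--Lefschetz theory, European Math. Soc., 2008.

\bibitem[Sr]{Sr} B.~Srinivasan, Quadratic unipotent blocks in general linear, unitary and symplectic groups, arXiv:1304.5465.

\end{thebibliography}

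\end{document}
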